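\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diver}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Sset}{\mathcal{S}}
\newcommand{\qc}{\mathrm{qc}}
\newcommand{\dd}{\,\mathrm{d}}

\title[The sharp rigidity constant in three dimensions]{The sharp geometric rigidity constant\\ in three dimensions}
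\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 49J45; Secondary 35A23, 74B20}
\keywords{Geometric rigidity, nonlinear Korn inequality, sharp constants, quasiconvex envelope, Lipschitz truncation, laminates}

\begin{document}
\begin{abstract}
We study the geometric rigidity estimate of Friesecke, James and M\"uller on the whole space. Lewicka and M\"uller showed that its optimal constant in the plane is $\sqrt2$, as in Korn's inequality, and the value in higher dimensions was left open. We prove that the optimal constant on $\R^3$ is $\sqrt3$. On $\R^n$ it is at least $\sqrt n$. The proof determines the quasiconvex envelope of $\dist^2(F,SO(3))$ for all matrices of operator norm at most $2/3$, where it equals $\frac79-\frac32\det F$. One inequality comes from a laminate of infinite order. For the other, we project a minimizing sequence onto maps whose gradients lie in dilates of a cubic convex body, and we test the projections against the divergence-free stress. We also compute the envelope whenever the two largest singular values agree, and we find the optimal bound on the sum of the two smallest signed singular values that excludes relaxation.
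\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Korn's inequality controls the gradient of a displacement by its symmetric part. In nonlinear elasticity, the skew-symmetric matrices are replaced by the group $SO(n)$, and strain is measured by
\[
 W(F):=\dist^2(F,SO(n)),\qquad F\in\R^{n\times n},
\]
with the distance taken in the Frobenius norm. The corresponding inequality is the geometric rigidity estimate of Friesecke, James and M\"uller \cite[Theorem~3.1]{FJM}. It states that for a bounded Lipschitz domain $\Omega\subset\R^n$ and $u\in H^1(\Omega;\R^n)$,
\begin{equation}\label{eq:FJM}
 \inf_{Q\in SO(n)}\int_\Omega|\nabla u-Q|^2\dd x\le C_\Omega\int_\Omega W(\nabla u)\dd x.
\end{equation}
The constant is invariant under dilations, so the estimate passes to the whole space. We denote by $\kappa_n$ the least number such that
\begin{equation}\label{eq:rigidity}
 \inf_{Q\in SO(n)}\|\nabla u-Q\|_{L^2(\R^n)}
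 \le\kappa_n\,\|\dist(\nabla u,SO(n))\|_{L^2(\R^n)}
\end{equation}
for all $u\in H^1_{\mathrm{loc}}(\R^n;\R^n)$.

The linearization of \eqref{eq:rigidity} is Korn's inequality on $\R^n$, whose optimal constant is $\sqrt2$ for every $n\ge2$. Lewicka and M\"uller \cite{LM} proved that $\kappa_2=\sqrt2$ as well. Their argument uses the fact that planar conformal matrices form a linear space, and it leaves open the value of $\kappa_n$ for $n\ge3$. The same difficulty occurs in the relaxation of $W$. Its quasiconvex envelope $W^{\qc}$ is known for $n=2$ from the work of \v Silhav\'y \cite{Silhavy} and Dolzmann \cite{Dolzmann}. For $n=3$ we are not aware of an earlier determination of $\kappa_3$, or of the value $W^{\qc}(0)$.

We compute $\kappa_3$, and we compute $W^{\qc}$ on two open sets of $3\times3$ matrices and on a family joining them. The exact value of $\kappa_n$ for $n\ge4$ and the rest of the three-dimensional envelope are not determined here; see Section~\ref{sec:open}.

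\subsection{Two ingredients of the proof}

The inequality $\kappa_3^2\le3$ is equivalent to the quasiconvexity of $W$ at $\frac23I$. The laminate that shows optimality has unbounded support, and its energy is governed by the determinant. Since $W$ grows only quadratically, the determinant cannot be used in a pointwise lower bound. It has to be truncated, and no loss can be afforded at any level of the truncation.

The first ingredient is a Lipschitz truncation defined by orthogonal projection in $L^2$. It replaces a periodic gradient $A$ by a gradient $B$ with values in a prescribed convex body $K$, in such a way that
\[
 B=A\ \text{ or }\ B\in\partial K\quad\text{almost everywhere},
 \qquad \int B\cdot(A-B)\ge0.
\]
The usual truncation by maximal functions \cite{AF}, \cite[Appendix]{FJM} loses constants. The integral inequality above is obtained by testing with a smoothing operator that preserves the constraint, an idea of Brezis and Stampacchia \cite{BS}. An obstacle problem also replaces a classical decomposition in the weak-type estimate of \cite{OSS}. Our bodies $K$ are dilates of a body bounded by the cubic $|B|^2+\det B=4$. We integrate over the dilation parameter, in the way that Burkholder's functional is assembled from \v Sver\'ak's function; see \cite{BMS,Sverak} and, in higher dimensions, \cite{Iwaniec}.

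The second ingredient is that only minimizing sequences need to be estimated. Such a sequence can be chosen together with a dual field, its stress, which is exactly divergence-free. Moreover, its gradients concentrate on the set where lamination does not lower the energy. The stress supplies an additional identity at the low levels of the truncation, and the concentration gives the right sign to the first-order error which this identity creates.

\subsection{Main results}

Our first result is the following.

\begin{theorem}\label{thm:main}
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item \textup{(The sharp constant.)} $\kappa_3=\sqrt3$. That is, for every $u\in H^1_{\mathrm{loc}}(\R^3;\R^3)$ there is $Q\in SO(3)$ such that
\[
 \int_{\R^3}|\nabla u-Q|^2\dd x\le3\int_{\R^3}\dist^2(\nabla u,SO(3))\dd x,
\]
and $3$ cannot be replaced by a smaller number.
\item \textup{(Growth with the dimension.)} $\kappa_n\ge\sqrt n$ for every $n\ge2$.
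\end{enumerate}
\end{theorem}

Thus the linear and nonlinear constants agree only in the plane.

To describe the relaxed energy, let $\nu_1(F)\ge\dots\ge\nu_{n-1}(F)\ge|\nu_n(F)|$ be the \emph{signed singular values} of $F$, so that $F=Q_1\diag(\nu_1,\dots,\nu_n)Q_2$ with $Q_1,Q_2\in SO(n)$.

\begin{theorem}\label{thm:envelope}
Let $F\in\R^{3\times3}$ and $\nu_i=\nu_i(F)$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item \textup{(Strong compression.)} If $\nu_1\le\frac23$, then
\[
 W^{\qc}(F)=\frac79-\frac32\det F.
\]
\item \textup{(Absence of relaxation.)} If $\nu_2+\nu_3\ge\frac43$, then $W^{\qc}(F)=W(F)$.
\item \textup{(Two equal stretches.)} If $\nu_1=\nu_2\ge\frac23$, then
\[
 W^{\qc}(F)=W(F)-\bigl(\tfrac43-\nu_2-\nu_3\bigr)_+^2.
\]
\end{enumerate}
\end{theorem}

By (c), the number $\frac43$ in (b) is optimal. The theorem covers all hydrostatic deformations:
\[
 W^{\qc}(tI)=
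 \begin{cases}
 3(t-1)^2,&t\ge\frac23,\\[1mm]
 \frac79-\frac32t^3,&|t|\le\frac23,\\[1mm]
 3t^2+2t+\frac{11}9,&t\le-\frac23.
 \end{cases}
\]

\subsection{Notation and organization}

We write $F\cdot G=\tr(F^{\mathsf T}G)$, $|F|^2=F\cdot F$ and $r_\pm=\max\{\pm r,0\}$. The set $O^-(3)$ consists of the orthogonal matrices of determinant $-1$. Spatial integrals without a domain are taken over $\T^n=\R^n/\mathbb Z^n$.

Section~\ref{sec:framework} relates $\kappa_n$ to $W^{\qc}$. Section~\ref{sec:laminate} contains the upper bounds for the envelope and proves Theorem~\ref{thm:main}(b). The truncation is constructed in Section~\ref{sec:truncation}, and the pointwise inequality that accompanies it is established in Section~\ref{sec:pointwise}. Section~\ref{sec:proof} completes the proofs, and Section~\ref{sec:open} lists open problems.

\section{Variational framework}\label{sec:framework}

\subsection{The quasiconvex envelope}

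We use the signed form of von Neumann's trace inequality \cite{MT},
\begin{equation}\label{eq:vN}
 F\cdot G\le\sum_{i=1}^n\nu_i(F)\nu_i(G).
\end{equation}
It gives
\[
 h(F):=\max_{Q\in SO(n)}F\cdot Q=\sum_{i=1}^n\nu_i(F),
 \qquad W(F)=|F|^2-2h(F)+n.
\]
The function $h$ is sublinear. If the entries of a diagonal matrix have nonnegative pairwise sums, then they are its signed singular values up to order, and $h$ equals the trace.

We recall from \cite[Chapters~5 and~6]{Dacorogna} that
\[
 W^{\qc}(F)=\inf_{\phi\in H^1(\T^n;\R^n)}\int W(F+\nabla\phi),
\]
and that smooth $\phi$ with compact support in the open unit cube give the same infimum. The function $W^{\qc}$ is continuous and convex along rank-one lines, and it satisfies $W^{\qc}(F)\le\int W^{\qc}(F+\nabla\phi)$ for $\phi\in H^1(\T^n;\R^n)$. Like $W$, it depends only on the signed singular values. Put
\[
 V(F):=|F|^2+n-W^{\qc}(F)=\sup_\phi\int\bigl(2h(F+\nabla\phi)-|\nabla\phi|^2\bigr).
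\]
The last expression shows that
\begin{equation}\label{eq:V}
 V\text{ is convex},\qquad V(F+P)\le V(F)+2h(P).
\end{equation}

\subsection{Rigidity as quasiconvexity at one matrix}

\begin{proposition}\label{prop:equiv}
Let $C>1$ and $t=1-1/C$. Then $\kappa_n^2\le C$ if and only if $W^{\qc}(tI)=W(tI)$.
\end{proposition}

\begin{proof}
Since $h$ is positively homogeneous, for every matrix $X$ we have
\[
 C\,W(I+X)-|X|^2=\frac Ct\bigl(W(tI+tX)-W(tI)\bigr)+2\tr X.
\]
Hence $W^{\qc}(tI)=W(tI)$ is equivalent to
\begin{equation}\label{eq:compact}
 \int_{\R^n}|\nabla\phi|^2\le C\int_{\R^n}W(I+\nabla\phi)
 \qquad\text{for all }\phi\in\mathcal C_c^\infty(\R^n;\R^n).
\end{equation}
If $\kappa_n^2\le C$, we obtain \eqref{eq:compact} by taking $u(x)=x+\phi(x)$ in \eqref{eq:rigidity}, because only $Q=I$ gives a finite norm.

Conversely, assume \eqref{eq:compact} and let $W(\nabla u)\in L^1(\R^n)$. Apply \eqref{eq:FJM} on balls with radii tending to infinity. Compactness of $SO(n)$ and Fatou's lemma give $Q$ with $\nabla u-Q\in L^2$. The curl-free field $Q^{\mathsf T}\nabla u-I$ is an $L^2$ limit of gradients of test functions. Since $\sqrt W$ is Lipschitz, \eqref{eq:compact} passes to the limit.
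\end{proof}

\subsection{A normalization in three dimensions}

For $n=3$ it is convenient to substitute $F=-\frac23A$ and to work with
\begin{equation}\label{eq:E}
 \begin{split}
 \E(A):=\tfrac94W\bigl(-\tfrac23A\bigr)-\tfrac74
 &=|A|^2-3h(-A)+5\\
 &=\min_{R\in O^-(3)}\bigl(|A|^2-3A\cdot R+5\bigr).
 \end{split}
\end{equation}
Here $h(-A)=\nu_1(A)+\nu_2(A)-\nu_3(A)$. Theorem~\ref{thm:envelope}(a) becomes
\begin{equation}\label{eq:goal}
 \E^{\qc}(A)=\det A\qquad\text{if }\nu_1(A)\le1.
\end{equation}
We also define
\[
 g(A):=\tfrac12\bigl(\nu_1(A)+\nu_2(A)\bigr)-\nu_3(A)-2.
\]

\section{Upper bounds by lamination}\label{sec:laminate}

The next proof is a condensed version of a staircase laminate, in the sense of \cite{Faraco,CFM}. Put $t_n=1-1/n$ and $D(\xi)=\diag(\xi_1,\dots,\xi_{n-1},-\xi_n)$.

\begin{proposition}\label{prop:staircase}
For every $\xi\in\R^n$,
\[
 W^{\qc}(D(\xi))\le|\xi|^2-\frac{2(n-2)}n\sum_i\xi_i+n-4t_n^2.
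\]
\end{proposition}

\begin{proof}
Let $\psi(\xi)=-V(D(\xi))+\frac{2(n-2)}n\sum_i\xi_i$. We must show that $\psi\le-4t_n^2$. By \eqref{eq:V}, $\psi$ is concave. It is symmetric, because permuting $\xi$ changes neither the singular values nor the determinant of $D(\xi)$. The bound $W^{\qc}(F)\le|F-I|^2$ gives
\[
 \psi(\xi)\le4\xi_n-\frac4n\sum_i\xi_i.
\]
With $\mathbf 1=(1,\dots,1)$, it follows that $m:=\sup\psi=\sup_{a\in\R}\psi(a\mathbf 1)\le0$.

By rank-one convexity, $r\mapsto\psi(a\mathbf 1+re_n)+r^2$ is convex. Its value is at most $-4t_n^2$ at $r=-2t_n$, and at most $m+\varepsilon^2$ at $r=\varepsilon>0$. Evaluating at $r=0$ and taking the supremum over $a$, we get
\[
 (2t_n+\varepsilon)m\le-4t_n^2\varepsilon+2t_n(m+\varepsilon^2).
\]
Thus $m\le-4t_n^2+2t_n\varepsilon$, and we let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(b)}]
Suppose that $t>0$ and $W^{\qc}(tI)=W(tI)$. The convex function $r\mapsto W^{\qc}(\diag(t,\dots,t,r))$ lies below $P(r)=(n-1)(t-1)^2+(r-1)^2$ and touches it at $r=t$. It therefore lies above the tangent line $P(r)-(r-t)^2$. At $r=-t$, Proposition~\ref{prop:staircase} gives
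\[
 P(-t)-4t^2\le W^{\qc}(D(t\mathbf 1))\le P(-t)-4t_n^2.
\]
Hence $t\ge t_n$, and Proposition~\ref{prop:equiv} yields $\kappa_n^2\ge n$.
\end{proof}

\begin{corollary}\label{cor:upper}
Let $n=3$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item If $\nu_1(A)\le1$, then $\E^{\qc}(A)\le\det A$.
\item For every $A$ one has $\E^{\qc}(A)\le\E(A)-g(A)_-^2$.
\end{enumerate}
\end{corollary}

\begin{proof}
The matrices $-\frac23\diag(\xi)$ and $D(\frac23\xi)$ have the same signed singular values. Hence Proposition~\ref{prop:staircase} reads
\begin{equation}\label{eq:stair3}
 \E^{\qc}(\diag\xi)\le|\xi|^2-(\xi_1+\xi_2+\xi_3)+1.
\end{equation}
In particular $\E^{\qc}\le1$ on $SO(3)$, while $\E=-1$ on $O^-(3)$. The function $\E^{\qc}(\diag\xi)-\xi_1\xi_2\xi_3$ is thus nonpositive at the vertices of $[-1,1]^3$. It is convex in each variable, which proves (a).

For (b), let $A=\diag(x,y,z)$ with $x\ge y\ge|z|$, and put $a=\frac12(x+y)$. By \eqref{eq:E} and \eqref{eq:stair3}, the convex function $r\mapsto\E^{\qc}(\diag(x,y,r))$ lies below both
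\[
 P_1(r)=x^2+y^2+r^2-6a+3r+5,\qquad
 P_2(r)=x^2+y^2+r^2-2a-r+1.
\]
On $[a-2,a]$ it therefore lies below the affine function
\[
 P_1(r)-(r-a+2)^2=P_2(r)-(r-a)^2.
\]
If $g(A)<0$, then $z\in[a-2,a]$, and the value of this function at $z$ is $\E(A)-g(A)^2$.
\end{proof}

\section{Lipschitz truncation by projection}\label{sec:truncation}

From now on $n=3$.

\subsection{The projection}

\begin{lemma}\label{lem:truncation}
Let $K\subset\R^{3\times3}$ be compact and convex, and let $A_0$ be an interior point of $K$. Let $A=A_0+\nabla\phi$, where $\phi\in H^1(\T^3;\R^3)$ is continuous. Then there is a Lipschitz map $\chi:\T^3\to\R^3$ such that $B=A_0+\nabla\chi$ satisfies:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=9mm]
\item $B\in K$ almost everywhere;
\item $\int B\cdot(A-B)\ge0$;
\item $B=A$ almost everywhere on $\{B\notin\partial K\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Lipschitz maps satisfying (i) form a nonempty closed convex subset of $L^2(\T^3;\R^3)$; call them admissible. Let $\chi$ be the orthogonal projection of $\phi$ onto this set. Then
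\begin{equation}\label{eq:VI}
 \int(\phi-\chi)\cdot(\widetilde\chi-\chi)\le0
 \qquad\text{for all admissible }\widetilde\chi.
\end{equation}
Since $K$ is convex, $\mathrm e^{\varepsilon\Delta}\chi$ is admissible. Insert it in \eqref{eq:VI}, divide by $\varepsilon$, and let $\varepsilon\to0$ in the Fourier series. This gives $\int\nabla(\phi-\chi)\cdot\nabla\chi\ge0$, which is (ii).

To prove (iii), consider a point at which $\chi$ is differentiable and the value $B_0$ of $B$ is interior to $K$. Take this point as the origin of coordinates $\xi$, and let $\ell$ be the affine approximation of $\chi$ there. Choose $\eta>0$ so that $K$ contains the closed balls of radius $5\eta$ about $A_0$ and $B_0$. Then choose $r_0\in(0,\frac12)$ so that $|\chi-\ell|\le\eta|\xi|$ for $|\xi|\le r_0$. For a unit vector $v$ and $r>0$, put
\[
 \delta=(1+r_0/r)^{-5},\qquad
 \theta=\bigl((1+|\xi|/r)^{-5}-\delta\bigr)_+,\qquad
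 \zeta=\theta\,(\ell-\chi+\eta rv).
\]
For $|\xi|<r_0$ we have $|\ell-\chi+\eta rv|\le\eta(r+|\xi|)$ and $|\nabla\theta|=5(\theta+\delta)/(r+|\xi|)$. Consequently, almost everywhere on $\T^3$,
\[
 B+\nabla\zeta=(1-\theta)B+\theta B_0+(\theta+\delta)Z,
 \qquad |Z|\le5\eta.
\]
The map $\widetilde\chi=(\chi+\zeta)/(1+\delta)$ is admissible, since
\[
 A_0+\nabla\widetilde\chi
 =\frac{(1-\theta)B+\theta(B_0+Z)+\delta(A_0+Z)}{1+\delta}\in K.
\]
Thus \eqref{eq:VI} gives
\[
 \int(\phi-\chi)\cdot\zeta\le\delta\int(\phi-\chi)\cdot\chi=O(r^5).
\]
Regard $\zeta$ as a compactly supported function on $\R^3$. As $r\to0$, the functions $\zeta(r\xi)/r$ converge pointwise to $\eta(1+|\xi|)^{-5}v$. They are bounded by the integrable function $\eta(1+|\xi|)^{-4}$. Dividing the last inequality by $r^4$, we obtain $v\cdot(\phi-\chi)(0)\le0$. Since $v$ is arbitrary, $\phi(0)=\chi(0)$.

Hence $\phi=\chi$ almost everywhere on $\{B\notin\partial K\}$. The gradients of two Sobolev maps agree almost everywhere on the set where the maps agree, and (iii) follows.
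\end{proof}

\subsection{A cubic convex body}

For $B\in\R^{3\times3}$ with signed singular values $b_1,b_2,b_3$, one has
\[
 4r^3-|B|^2r-\det B=\tfrac12\det(2rI-L),\qquad
 L=\begin{pmatrix}0&b_3&b_2\\ b_3&0&b_1\\ b_2&b_1&0\end{pmatrix}.
\]
The left-hand side is a homogeneous polynomial in $(r,B)$, and all its roots in $r$ are real. By G\aa rding's theorem \cite{Garding}, the largest root of such a polynomial is a convex function of $B$. We denote it by $N(B)$. It is positively homogeneous and equals half of the largest eigenvalue of $L$. Testing $L$ with $(0,1,1)$ and $(1,1,1)$, and estimating its absolute row sums, we find
\begin{equation}\label{eq:N}
 \max\bigl\{\tfrac12\nu_1(B),\tfrac13h(B)\bigr\}\le N(B)\le\nu_1(B).
\end{equation}
Thus, for $\lambda>0$, the set $\{N\le\lambda\}$ is a convex body with boundary $\{N=\lambda\}$. Define
\[
 T(B):=\tfrac12(B+\cof B).
\]

\begin{lemma}\label{lem:cubic}
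Let $N(B)=1$, and put $e=|B|^2-3$, $f=3-h(B)$ and $T=T(B)$. Then
\[
 \det B=1-e,\qquad T\cdot B=3-e,\qquad 0\le f\le e,\qquad \nu_1(T)\le1.
\]
If $A$ has signed singular values $x,y,z$, then
\begin{align}
 T\cdot A&\le h(A)+z_-\min\bigl\{\tfrac e4,\tfrac12\bigr\},\label{eq:T1}\\
 T\cdot A&\le h(A)+\bigl(-z-\tfrac y2\bigr)_+.\label{eq:T2}
\end{align}
\end{lemma}

\begin{proof}
The first two identities follow from $|B|^2+\det B=4$ and $\cof B\cdot B=3\det B$. By \eqref{eq:N}, $f\ge0$, and we may write $b_1=2\cos\alpha_1$, $b_2=2\cos\alpha_2$ with $0\le\alpha_1\le\alpha_2\le\pi/2$. Solving $|B|^2+\det B=4$ for $b_3$ gives $b_3=-2\cos(\alpha_2\pm\alpha_1)$. As $b_3\ge-b_2$, the minus sign can occur only if $\alpha_1=0$. Therefore
\[
 b_i=2\cos\alpha_i,\qquad\alpha_i\ge0,\qquad\alpha_1+\alpha_2+\alpha_3=\pi.
\]
The identity $\sum\cos\alpha_i=1+4\prod\sin(\alpha_i/2)$ gives
\[
 e-f=h(B)-2-\det B=8\prod_i\sin\frac{\alpha_i}2-8\prod_i\cos\alpha_i.
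\]
This is nonnegative if $\alpha_3\ge\pi/2$. Otherwise all cosines are nonnegative, and we reach the same conclusion by multiplying the three inequalities $\cos\alpha_j\cos\alpha_k\le\sin^2(\alpha_i/2)$. Here and below $\{i,j,k\}=\{1,2,3\}$.

Up to rotations on both sides, $T$ is diagonal with entries
\[
 \tfrac12(b_i+b_jb_k)=\cos(\alpha_j-\alpha_k).
\]
Its signed singular values $\tau_i$ arise from these entries by a permutation and an even number of sign changes. Hence they have the two representations
\[
 \tau_i=\tfrac12(c_i+c_jc_k)=u_j\cdot u_k,
\]
where $c\in\R^3$ satisfies $|c|^2=3+e$, and $u_1,u_2,u_3$ are unit vectors in the plane. In particular $|\tau_i|\le1$. The first representation gives
\[
 \tau_1+\tau_2-\tau_3=1+\tfrac e4-\tfrac14(c_1+c_2-c_3-1)^2\le1+\tfrac e4.
\]
Expanding $|u_1+u_2-u_3|^2\ge0$ and $|u_1+u_2-2u_3|^2\ge0$ gives
\[
 \tau_1+\tau_2-\tau_3\le\tfrac32,\qquad \tau_1+\tau_2-\tfrac12\tau_3\le\tfrac32.
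\]

By \eqref{eq:vN}, $T\cdot A\le\tau_1x+\tau_2y+\tau_3z$. This is at most $h(A)$ if $z\ge0$. If $z=-p<0$, it is at most
\[
 (x-p)+(y-p)+p(\tau_1+\tau_2-\tau_3),
\]
which proves \eqref{eq:T1}. It is also at most $h(A)+y\,l(p/y)$, where
\[
 l(r)=\tau_1+\tau_2-r\tau_3-(2-r).
\]
This affine function satisfies $l(0)\le0$, $l(\frac12)\le0$ and $l(1)\le\frac12$. Thus $l(r)\le(r-\frac12)_+$ on $[0,1]$, which proves \eqref{eq:T2}.
\end{proof}

\section{The pointwise inequality}\label{sec:pointwise}

For $A,B\in\R^{3\times3}$ and $R\in O^-(3)$, define
\[
 \G_\lambda(A,R,B):=\frac12(B-2A+3R)\cdot(A-B)+\frac{\lambda-1}2\,T(B/\lambda)\cdot(A-B)
\]
if $1\le\lambda\le\frac43$, and
\[
 \G_\lambda(A,R,B):=\frac43\Bigl(T(B/\lambda)\cdot(A-B)+\frac{\det B-\det A}{\lambda^2}\Bigr)
\]
if $\lambda>\frac43$. In both cases $\G_\lambda(A,R,A)=0$. We maximize over the values of $B$ that Lemma~\ref{lem:truncation} allows, and integrate over the levels:
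\begin{gather*}
 \Gamma_\lambda(A,R):=\max\bigl\{\G_\lambda(A,R,B):\ N(B)\le\lambda,\ (\lambda-N(B))(A-B)=0\bigr\},\\
 \Theta(A,R):=\int_1^\infty\Gamma_\lambda(A,R)\dd\lambda.
\end{gather*}
By \eqref{eq:N}, the choice $B=A$ is allowed only if $\lambda\ge h(A)/3$.

If $\lambda>\frac43$ and $N(B)=\lambda$, Lemma~\ref{lem:cubic} gives
\begin{equation}\label{eq:Ghigh}
 \G_\lambda(A,R,B)=\frac43\Bigl(T(B/\lambda)\cdot A-2\lambda-\frac{\det A}{\lambda^2}\Bigr).
\end{equation}
Hence $\Gamma_\lambda=0$ for $\lambda>\max\{\frac43,2|A|\}$, and $\int_1^\infty|\Gamma_\lambda|\dd\lambda\le C(1+|A|)^4$. The constraint in the definition of $\Gamma_\lambda$ is closed in $(\lambda,A,B)$. So $\Gamma_\lambda(A,R)$ is jointly upper semicontinuous on each of the two ranges of $\lambda$, and $\Theta$ is upper semicontinuous by Fatou's lemma.

\begin{proposition}\label{prop:pointwise}
On the set
\[
 \Sset:=\bigl\{(A,R)\in\R^{3\times3}\times O^-(3):\ A\cdot R=h(-A),\ g(A)\ge0\bigr\}
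\]
one has $\Theta(A,R)\le\E(A)-\det A$.
\end{proposition}

The rest of this section proves the proposition. We fix $(A,R)\in\Sset$ and omit it from the notation.

\subsection{Coordinates}

Since $R$ maximizes $A\cdot R$ over $O^-(3)$, the matrix $R^{\mathsf T}A$ is symmetric. Comparison with half-turns shows that its eigenvalues have nonnegative pairwise sums. All our quantities are invariant when $A,R,B$ are multiplied by the same rotations on the left and on the right. We may therefore assume that
\[
 R=\diag(1,1,-1),\qquad A=\diag(x,y,z),\qquad x\ge y\ge|z|.
\]
Write $g=g(A)\ge0$, $h=h(A)$, $J=\det A$, and
\[
 a=\frac{x+y}2,\qquad w=\frac{x-y}2,\qquad s=\frac{h-1}3,\qquad q=w^2+\frac{g^2}3.
\]
Then $a=1+s+\frac g3$ and $z=s-1-\frac{2g}3$. The inequality $y+z\ge0$ becomes
\begin{equation}\label{eq:cone}
 w+\frac g3\le2s;
\end{equation}
in particular $s\ge0$. The matrix
\[
 Y:=A-R=sI+\diag\bigl(\tfrac g3+w,\ \tfrac g3-w,\ -\tfrac{2g}3\bigr)
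\]
has diagonal entries with nonnegative pairwise sums, and
\begin{equation}\label{eq:Y}
 |Y|^2=3s^2+2q,\qquad Y\cdot R=s+\tfrac43g,\qquad
 \E=3s^2-s-1+2q-\tfrac43g.
\end{equation}
For $M>0$ put
\[
 \Sigma_M:=\E-\frac JM-(M-1)h+M^2-1.
\]
Using $\E=2a^2+2w^2+z^2-6a+3z+5$ and $g=a-z-2$, we obtain
\begin{equation}\label{eq:Sigma}
 \begin{split}
 \Sigma_M&=(a-M)^2+2w^2+g^2-\frac zM(x-M)(y-M)\\
 &=\Bigl(1-\frac zM\Bigr)(a-M)^2+\Bigl(2+\frac zM\Bigr)w^2+g^2.
 \end{split}
\end{equation}

\subsection{Low and high levels}

Define
\[
 \varphi(v)=(1-v)(1+3v),\qquad s_0=\min\{s,\tfrac13\},\qquad
 H(\lambda)=\frac{36\lambda}{5+16s_0}-2.
\]
Note that $H(\lambda)>0$ for $\lambda\ge1$.

\begin{lemma}[Low levels]\label{lem:low}
If $1\le\lambda\le\frac43$ and $N(B)=\lambda$, then
\[
 \G_\lambda(A,R,B)\le\varphi(\lambda-s)+H(\lambda)q-\tfrac12g.
\]
\end{lemma}

\begin{proof}
Let $e,f,T$ be associated with $\widehat B=B/\lambda$ as in Lemma~\ref{lem:cubic}. We have
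\[
 (B-2A+3R)\cdot(A-B)=3-|B|^2+3B\cdot Y-2|Y|^2-Y\cdot R.
\]
Inserting \eqref{eq:Y}, $|B|^2=\lambda^2(3+e)$ and $T\cdot B=\lambda(3-e)$ yields
\begin{equation}\label{eq:Glow}
 \begin{split}
 2\G_\lambda={}&2\varphi(\lambda-s)-4q-\tfrac43g\\
 &+\lambda\bigl(3\widehat B\cdot Y-9s-e\bigr)+(\lambda-1)(T\cdot A-h).
 \end{split}
\end{equation}
Now $z_-\le1+\frac23g$ and $\lambda-1\le\min\{\frac\lambda4,\frac13\}$. By \eqref{eq:T1},
\[
 (\lambda-1)(T\cdot A-h)\le\frac{\lambda e}{16}+\frac g9.
\]
The signed singular values of $\widehat B$ have sum $3-f$, and their squared deviations from the mean add up to $e+2f-f^2/3$. For $Y$ the corresponding numbers are $3s$ and $2q$. Thus \eqref{eq:vN} and the Cauchy--Schwarz inequality give
\[
 \widehat B\cdot Y\le s(3-f)+\sqrt{2q(e+2f)}.
\]
With $k=(5+16s_0)/16$, we have
\[
 \tfrac{15}{16}e+3s_0f-k(e+2f)=\bigl(\tfrac58-s_0\bigr)(e-f)\ge0.
\]
The second line of \eqref{eq:Glow} is therefore at most
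\[
 \lambda\Bigl(3\sqrt{2q(e+2f)}-k(e+2f)\Bigr)+\frac g9
 \le\frac{72\lambda q}{5+16s_0}+\frac g9.
\]
Since $g\ge0$, the lemma follows.
\end{proof}

For the high levels, put
\[
 \beta=a-\tfrac43=s-\tfrac13+\tfrac g3,\qquad
 \gamma=\bigl(-z-\tfrac y2\bigr)_+=\bigl(g+\tfrac w2-\tfrac32\beta\bigr)_+.
\]

\begin{lemma}[High levels]\label{lem:high}
There is $M\ge\max\{\frac43,\frac h3\}$ such that, with $\mu=M-\frac43$,
\[
 \int_{4/3}^\infty\Gamma_\lambda\dd\lambda\le\frac43\bigl(\Sigma_{4/3}-\Sigma_M+\mu\gamma\bigr).
\]
\end{lemma}

\begin{proof}
Let $\omega(\lambda)=\frac43(h+\gamma-2\lambda-J/\lambda^2)$. For $\lambda>\frac43$, formulas \eqref{eq:Ghigh} and \eqref{eq:T2} give $\Gamma_\lambda\le\omega(\lambda)$ if $\lambda<h/3$, and $\Gamma_\lambda\le\omega(\lambda)_+$ otherwise. Since $J\le(h/3)^3$, the function $\omega$ is nonincreasing for $\lambda\ge h/3$, and it tends to $-\infty$. Hence $\int_{4/3}^\infty\Gamma_\lambda\dd\lambda\le\int_{4/3}^M\omega\dd\lambda$ for some $M$ as stated. Finally, $\omega(\lambda)=\frac43(\gamma-\partial_\lambda\Sigma_\lambda)$.
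\end{proof}

We keep these values of $M$ and $\mu$, and we distinguish two cases.

\subsection{The case \texorpdfstring{$s\ge\frac13$}{s at least 1/3}}

Let $1\le\lambda\le\frac43$. If the choice $B=A$ is allowed, then $\frac13\le\lambda-s\le1$, so $\varphi(\lambda-s)\ge0$. Lemma~\ref{lem:low} therefore gives $\Gamma_\lambda\le\varphi(\lambda-s)+H(\lambda)q$ on the whole interval. Integrating,
\[
 \int_1^{4/3}\Gamma_\lambda\dd\lambda
 \le-s^2+\frac53s-\frac7{27}+\Bigl(\frac{42}{31}-\frac23\Bigr)q.
\]
On the other hand, \eqref{eq:Y} gives
\[
 \E-J-\frac43\Sigma_{4/3}=-\frac13\E+\frac49h-\frac{28}{27}
 =-s^2+\frac53s-\frac7{27}-\frac23q+\frac49g.
\]
Together with Lemma~\ref{lem:high}, these formulas show that
\[
 \E-J-\Theta\ge\frac43(\Sigma_M-\mu\gamma)-\frac{42}{31}q.
\]
Since $\frac{64}{45}>\frac{42}{31}$, it suffices to prove
\begin{equation}\label{eq:caseB}
 \Sigma_M-\mu\gamma\ge\tfrac{16}{15}q.
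\end{equation}

If $z\ge0$, then $\gamma=0$ and $z\le h/3\le M$, so \eqref{eq:Sigma} gives $\Sigma_M\ge2q$.

Let $z=-p<0$. Since $\sqrt{xy}\ge p$,
\[
 \frac pM(x-M)(y-M)\ge-p(\sqrt x-\sqrt y)^2
 =-\frac{2pw^2}{a+\sqrt{xy}}\ge-\frac{2pw^2}{a+p}.
\]
In the present case $\beta\ge g/3$, so $2p-a=2g-3\beta\le g$. If $2p>a$, then also $w\le a-p\le\frac13(a+p)$. Whatever the sign of $2p-a$, it follows that
\[
 \frac{2pw^2}{a+p}=\frac23w^2+\frac{2(2p-a)}{3(a+p)}w^2\le\frac23w^2+\frac29gw.
\]
With $j=a-M=\beta-\mu$, we conclude from \eqref{eq:Sigma} that
\[
 \Sigma_M\ge j^2+\tfrac43w^2+g^2-\tfrac29gw.
\]
By the arithmetic--geometric mean inequality and completion of the square in $j$,
\[
 \mu\gamma\le\tfrac16\bigl(g+\tfrac w2-\tfrac32j\bigr)^2
 \le j^2+\tfrac4{15}\bigl(g+\tfrac w2\bigr)^2.
\]
Hence
\[
 \Sigma_M-\mu\gamma-\tfrac{16}{15}q\ge\tfrac1{45}\bigl(9w^2-22gw+17g^2\bigr)\ge0,
\]
which is \eqref{eq:caseB}.

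\subsection{The case \texorpdfstring{$s\le\frac13$}{s at most 1/3}}

By \eqref{eq:cone}, we have $w\le2s\le\frac23$ and $g\le6s$. The number $p=-z=1-s+\frac23g$ lies in $(0,2]$, and $\beta\le g/3$.

\emph{Step 1: the available energy.}
Formula \eqref{eq:Sigma} at level $1$ gives
\[
 \E-J=\Sigma_1=2s^2-s^3+\tfrac43sg+\bigl(1+s-\tfrac23g\bigr)w^2
 +\bigl(\tfrac{11}9+\tfrac s3\bigr)g^2+\tfrac2{27}g^3.
\]
By \eqref{eq:cone}, $\frac43sg\ge\frac23gw+\frac29g^2$, and $\frac23gw^2\le\frac49gw$. Thus
\begin{equation}\label{eq:A1}
 \E-J\ge2s^2-s^3+(1+s)w^2+\tfrac29gw+\tfrac{13}9g^2.
\end{equation}

\emph{Step 2: the high levels.}
The function $2-p/\lambda$ is increasing. The function $(a-\lambda)^2/\lambda$ is nonnegative, and it is increasing for $\lambda\ge a$. Hence \eqref{eq:Sigma} gives
\[
 \Sigma_{4/3}-\Sigma_M\le2\beta\mu-\mu^2+\tfrac34p\beta_+^2.
\]
In this case $\gamma=g+\frac w2-\frac32\beta$, so $\beta+\frac\gamma2\le\frac1{12}(7g+3w)$. Maximizing over $\mu\ge0$ in Lemma~\ref{lem:high}, we obtain
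\begin{equation}\label{eq:A2}
 \int_{4/3}^\infty\Gamma_\lambda\dd\lambda
 \le\tfrac43\bigl(\beta+\tfrac\gamma2\bigr)_+^2+p\beta_+^2
 \le\tfrac1{108}(7g+3w)^2+\tfrac29g^2.
\end{equation}

\emph{Step 3: the low levels.}
We claim that
\begin{equation}\label{eq:A3}
 \int_1^{4/3}\Gamma_\lambda\dd\lambda\le2s^2-s^3+\bigl(\tfrac56+s\bigr)w^2+\tfrac13g^2.
\end{equation}
By Lemma~\ref{lem:low},
\[
 \Gamma_\lambda\le\bigl(\varphi(\lambda-s)+H(\lambda)w^2\bigr)_+
 +\bigl(\tfrac13H(\lambda)g^2-\tfrac12g\bigr)_+.
\]
If $s=0$, then $w=g=0$ and the right-hand side vanishes. Let $s>0$ and $\overline H=H(\frac43)$. The Cauchy--Schwarz inequality gives $\frac{49}{5+16s}\le5+\frac1{4s}$, so $\overline H\le3+\frac1{4s}$. Since $g\le6s$, the second positive part is at most $g^2$, and its integral is at most $\frac13g^2$.

For the first positive part, note that $\varphi(\lambda-s)\ge0$ on $[1,1+s]$, with integral $2s^2-s^3$. For $\lambda\ge1+s$ we have $\varphi(\lambda-s)\le-4(\lambda-1-s)$. Using $w^2\le4s^2$, we bound the integral of this part by
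\[
 2s^2-s^3+w^2\int_1^{1+s}H\dd\lambda+\frac{\overline H^2w^4}8
 \le2s^2-s^3+w^2\Bigl(\int_1^{1+s}H\dd\lambda+\frac{(s\overline H)^2}2\Bigr).
\]
The inequality $(4s-1)^2\ge0$ is equivalent to $\frac s{5+16s}\le\frac{1+5s}{81}$. It gives
\[
 \int_1^{1+s}H\dd\lambda\le\frac{42s}{5+16s}-2s\le\frac{14+16s}{27},
 \qquad s\overline H\le\frac{16+26s}{27}.
\]
Finally,
\[
 \frac{14+16s}{27}+\frac12\Bigl(\frac{16+26s}{27}\Bigr)^2\le\frac56+s
 \qquad\text{for }0\le s\le\tfrac13.
\]
Indeed, the left-hand side is convex, and its endpoint values are $\frac{506}{729}<\frac56$ and $\frac{7436}{6561}<\frac76$. This proves \eqref{eq:A3}.

Subtracting \eqref{eq:A2} and \eqref{eq:A3} from \eqref{eq:A1}, we arrive at
\[
 \E-J-\Theta\ge\tfrac1{12}w^2-\tfrac16gw+\tfrac{47}{108}g^2
 =\tfrac1{12}(w-g)^2+\tfrac{19}{54}g^2\ge0.
\]
The proof of Proposition~\ref{prop:pointwise} is complete.\qed

\section{Proof of Theorems~\texorpdfstring{\ref{thm:main} and~\ref{thm:envelope}}{1.1 and 1.2}}\label{sec:proof}

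\subsection{The envelope under strong compression}

\begin{proof}[Proof of Theorem~\ref{thm:envelope}\textup{(a)}]
We prove \eqref{eq:goal}. By Corollary~\ref{cor:upper}(a) and continuity, it is enough to show that $m:=\E^{\qc}(A_0)\ge\det A_0$ when $\nu_1(A_0)<1$.

\emph{Step 1: a minimizing sequence with divergence-free stress.}
Choose smooth periodic maps $\psi_k$ with $\int\E(A_0+\nabla\psi_k)\to m$. Choose measurable $R_k:\T^3\to O^-(3)$ attaining the minimum in \eqref{eq:E} for $A_0+\nabla\psi_k$. Let $A_k=A_0+\nabla\phi_k$ minimize
\[
 \int\bigl(|A|^2-3A\cdot R_k+5\bigr)
\]
among periodic gradients $A$ with mean $A_0$. Then
\begin{equation}\label{eq:stress}
 \diver(2A_k-3R_k)=0.
\end{equation}
The fields $R_k$ are uniformly bounded. By the Calder\'on--Zygmund estimate, $(A_k)$ is bounded in $L^5$, and in particular each $\phi_k$ is continuous.

Quasiconvexity of $\E^{\qc}$, Corollary~\ref{cor:upper}(b) and the choice of $A_k$ give
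\[
 m+\int g(A_k)_-^2\le\int\E(A_k)
 \le\int\bigl(|A_k|^2-3A_k\cdot R_k+5\bigr)\le m+o(1).
\]
Therefore
\begin{equation}\label{eq:concentration}
 \int\E(A_k)\to m,\qquad
 \int\bigl(g(A_k)_-^2+h(-A_k)-A_k\cdot R_k\bigr)\to0.
\end{equation}

\emph{Step 2: truncation at every level.}
Fix $k$ and $\lambda\ge1$. By \eqref{eq:N}, $A_0$ is an interior point of $K=\{N\le\lambda\}$. Let $B$ be the truncation of $A_k$ given by Lemma~\ref{lem:truncation}. The field $A_k-B$ is the gradient of a periodic map. Since $\cof B$ is divergence-free and \eqref{eq:stress} holds,
\[
 \int\cof B\cdot(A_k-B)=\int(2A_k-3R_k)\cdot(A_k-B)=0.
\]
Moreover,
\[
 \int\det B=\int\det A_k=\det A_0,\qquad\int B\cdot(A_k-B)\ge0.
\]
These relations show that $\int\G_\lambda(A_k,R_k,B)\ge0$ in both ranges of $\lambda$. By parts (i) and (iii) of Lemma~\ref{lem:truncation}, $\G_\lambda(A_k,R_k,B)\le\Gamma_\lambda(A_k,R_k)$ almost everywhere. Thus $\int\Gamma_\lambda(A_k,R_k)\ge0$ for every $\lambda\ge1$, and Fubini's theorem gives
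\begin{equation}\label{eq:Theta}
 \int\Theta(A_k,R_k)\ge0.
\end{equation}

\emph{Step 3: passage to the limit.}
Let $\pi_k$ be the distribution of $(A_k,R_k)$ on $\R^{3\times3}\times O^-(3)$. These probability measures have bounded fifth moments, so a subsequence converges weakly to a probability measure $\pi$. The second integrand in \eqref{eq:concentration} is a continuous nonnegative function of $(A_k,R_k)$ with zero set $\Sset$. Hence $\pi$ is supported in $\Sset$.

The function $\Theta+\det-\E$ is upper semicontinuous and has growth of order at most four. By \eqref{eq:concentration}, \eqref{eq:Theta} and Proposition~\ref{prop:pointwise},
\[
 \det A_0-m\le\limsup_{k\to\infty}\int(\Theta+\det-\E)\dd\pi_k
 \le\int(\Theta+\det-\E)\dd\pi\le0.\qedhere
\]
\end{proof}

\subsection{The sharp constant and the remaining formulas}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(a)}]
By Theorem~\ref{thm:envelope}(a),
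\[
 W^{\qc}\bigl(\tfrac23I\bigr)=\tfrac79-\tfrac49=\tfrac13=W\bigl(\tfrac23I\bigr).
\]
Proposition~\ref{prop:equiv} gives $\kappa_3^2\le3$, and its proof supplies the rotation $Q$. The reverse inequality is part (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:envelope}\textup{(b)} and \textup{(c)}]
In both cases $\nu_2\ge\frac23$, and we may take $F=\diag(\nu_1,\nu_2,\nu_3)$. Put
\[
 c=\min\bigl\{\tfrac23,\ \nu_2+\nu_3-\tfrac23\bigr\}\in\bigl[-\tfrac23,\tfrac23\bigr],
 \qquad F_0=\diag\bigl(\tfrac23,\tfrac23,c\bigr).
\]
The diagonal entries of each of $F$, $F_0$ and $F-F_0$ have nonnegative pairwise sums. Hence $h(F)=h(F_0)+h(F-F_0)$. Since $W-W^{\qc}=V-2h$, inequality \eqref{eq:V} and part (a) give
\[
 0\le(W-W^{\qc})(F)\le(W-W^{\qc})(F_0)
 =\bigl(\tfrac23-c\bigr)^2=\bigl(\tfrac43-\nu_2-\nu_3\bigr)_+^2.
\]
This proves (b) and one inequality in (c). Corollary~\ref{cor:upper}(b), applied to $A=-\frac32F$, states that
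\[
 (W-W^{\qc})(F)\ge\Bigl(\frac43-\frac{\nu_1+\nu_2}2-\nu_3\Bigr)_+^2.
\]
For $\nu_1=\nu_2$ this is the other inequality.
\end{proof}

\section{Open problems}\label{sec:open}

The lower bound in Theorem~\ref{thm:main}(b) is an equality for $n=2$ by \cite{LM}, and for $n=3$ by part (a).

\begin{conjecture}[Higher dimensions]
$\kappa_n=\sqrt n$ for every $n\ge4$.
\end{conjecture}

By Proposition~\ref{prop:equiv}, this amounts to the quasiconvexity of $W$ at $(1-1/n)I$. The cubic body and the pointwise inequality are the parts of our proof that are specific to three dimensions.

\begin{question}[The rest of the envelope]
What is $W^{\qc}(F)$ for $n=3$ when $\nu_1>\max\{\nu_2,\frac23\}$ and $\nu_2+\nu_3<\frac43$? The upper bounds in Theorem~\ref{thm:envelope} come from lamination. Is lamination also optimal in this region?
\end{question}

\begin{question}[Attainment]
Is there a map $u$ with $0<\int_{\R^3}W(\nabla u)\dd x<\infty$ for which \eqref{eq:rigidity} is an equality?
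\end{question}

\begin{thebibliography}{99}

\bibitem{AF} E. Acerbi and N. Fusco, \emph{Semicontinuity problems in the calculus of variations}, Arch. Rational Mech. Anal. \textbf{86} (1984), 125--145.

\bibitem{BMS} A. Baernstein II and S. J. Montgomery-Smith, \emph{Some conjectures about integral means of $\partial f$ and $\bar\partial f$}, in: Complex Analysis and Differential Equations (Uppsala, 1997), Uppsala University, 1999, 92--109.

\bibitem{BS} H. Brezis and G. Stampacchia, \emph{Sur la r\'egularit\'e de la solution d'in\'equations elliptiques}, Bull. Soc. Math. France \textbf{96} (1968), 153--180.

\bibitem{CFM} S. Conti, D. Faraco and F. Maggi, \emph{A new approach to counterexamples to $L^1$ estimates: Korn's inequality, geometric rigidity, and regularity for gradients of separately convex functions}, Arch. Ration. Mech. Anal. \textbf{175} (2005), 287--300.

\bibitem{Dacorogna} B. Dacorogna, \emph{Direct Methods in the Calculus of Variations}, 2nd ed., Springer, New York, 2008.

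\bibitem{Dolzmann} G. Dolzmann, \emph{Regularity of minimizers in nonlinear elasticity -- the case of a one-well problem in nonlinear elasticity}, Technische Mechanik \textbf{32} (2012), 189--194.

\bibitem{Faraco} D. Faraco, \emph{Milton's conjecture on the regularity of solutions to isotropic equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{20} (2003), 889--909.

\bibitem{FJM} G. Friesecke, R. D. James and S. M\"uller, \emph{A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity}, Comm. Pure Appl. Math. \textbf{55} (2002), 1461--1506.

\bibitem{Garding} L. G\aa rding, \emph{An inequality for hyperbolic polynomials}, J. Math. Mech. \textbf{8} (1959), 957--965.

\bibitem{Iwaniec} T. Iwaniec, \emph{Nonlinear Cauchy--Riemann operators in $\R^n$}, Trans. Amer. Math. Soc. \textbf{354} (2002), 1961--1995.

\bibitem{LM} M. Lewicka and S. M\"uller, \emph{On the optimal constants in Korn's and geometric rigidity estimates, in bounded and unbounded domains, under Neumann boundary conditions}, Indiana Univ. Math. J. \textbf{65} (2016), 377--397.

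\bibitem{MT} H. Miranda and R. C. Thompson, \emph{A trace inequality with a subtracted term}, Linear Algebra Appl. \textbf{185} (1993), 165--172.

\bibitem{OSS} Y. Ouyang, D. Spector and C. B. Stockdale, \emph{A dimension-free weak-type $(1,1)$ bound for the vector Riesz transform}, preprint, 2026.

\bibitem{Silhavy} M. \v Silhav\'y, \emph{Rank 1 convex hulls of isotropic functions in dimension 2 by 2}, Math. Bohem. \textbf{126} (2001), 521--529.

\bibitem{Sverak} V. \v Sver\'ak, \emph{Examples of rank-one convex functions}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{114} (1990), 237--242.

\end{thebibliography}

\end{document}
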